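# Self-Similarity Among Energy Eigenstates at the Scale of the Level Spacing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zhang, Wang and Wu proposed, on heuristic and numerical grounds, that the fraction of eigenstates of a given type in an energy shell takes its classical value once the shell holds many states. We prove this for their main example, the circular billiard, at the optimal scale. It holds for almost all shells whose mean population tends to infinity, however slowly, and the fluctuations in shells of fixed width obey an exact limiting law. Both facts follow from our main result: the desymmetrized spectrum of the circular billiard has Poisson pair correlation, as predicted by Berry and Tabor. The method covers integrable systems with two degrees of freedom whose energy curve is analytic, curved and not a centered conic. No Diophantine condition or average over systems is needed.

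## I. Introduction

Berry and Tabor conjectured that the levels of a generic integrable system have Poisson statistics [1]. For pair correlation this is known for almost all flat tori [2]. For individual systems it is known for certain tori, boxes and related models [3–6], whose levels are quadratic in the quantum numbers and whose parameters are Diophantine. The levels of the circular billiard are not quadratic. They are described by a lattice point problem [7], which gives the Weyl remainder $O(E^{0.3145})$ [8]. This controls only shells containing a power of $E$ states.

For eigenstates, Percival conjectured that different types occur in proportion to classical phase-space volumes [9]. Gomes proved this for almost all mushroom billiards, as a statement about density in the whole spectrum [10]. Zhang, Wang and Wu [11] proposed that the same proportions appear in any shell with statistically many states, and called this self-similarity. Their evidence is a Planck-cell argument and numerical computation.

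In this work we prove self-similarity down to the level spacing. This requires counting integer points of size $Q$ within distance $1/Q$ of a cone in $\mathbb R^4$. Huang's asymptotic formula for such counts [12] needs a distance larger by a factor $\exp(c\sqrt{\log Q})$. At the critical distance, Smith [13] obtained the sharp lower bound from Ratner's theorem. The matching upper bound is the main difficulty, and we prove it for the cones that arise from pairs of levels. To our knowledge, Poisson pair correlation was not previously known for any billiard with a curved boundary.

Several ideas are borrowed. The passage to a family of lattices follows Beresnevich [14]. The height functions and the role of nearly isotropic planes come from Eskin, Margulis and Mozes [3,15]. Combining contraction with avoidance is the strategy of Kim and of Kim and Oh [16], and our equidistribution argument follows Shah [17]. Our additions are an avoidance estimate driven by the departure of the energy curve from a conic, and a height bound that extends into the whispering-gallery region.

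We treat the circular billiard first, then state the general theorem and give examples. The main proofs are in the appendices.

## II. Self-Similarity in Narrow Energy Shells

### A. Circular Billiard

Take $\hbar$, the mass and the radius equal to 1. The levels are $E_{nm}=k_{nm}^2/2$, where $k_{nm}$ is the $n$th positive zero of $J_{|m|}$. As in [11], we classify an eigenstate by the radius of its blank region, $\Re_{nm}=|m|/k_{nm}$. The classical fraction of orbits with this radius in an interval $A\subset[0,1]$ is
$$
g(A)=\frac4\pi\int_A\sqrt{1-u^2}\,du .
$$
The states with $m\ge0$ and $\Re_{nm}\in A$ have asymptotic density $g(A)/4$ per unit energy (Appendix D).

**Theorem 1.** Let $A,A'\subset[0,1]$ and $J\subset\mathbb R$ be bounded intervals. Count the ordered pairs $(n,m)\ne(n',m')$ with $m,m'\ge0$ and
$$
E_{nm}\le E,\qquad E_{nm}-E_{n'm'}\in J,\qquad \Re_{nm}\in A,\qquad \Re_{n'm'}\in A' .
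$$
As $E\to\infty$, their number is
$$
\Big(\frac{g(A)}4\,\frac{g(A')}4\,|J|+o(1)\Big)E. \tag{1}
$$

The case $A=A'=[0,1]$ is the Berry–Tabor conjecture for the pair correlation of the disk. The general case says that the types of nearby eigenstates are also uncorrelated.

Now include both signs of $m$. Let $N$ be the number of states in the shell $[E_c-\Delta E/2,E_c+\Delta E/2]$, and let $N_A$ be the number with $\Re_{nm}\in A$. The ratio studied in [11] is $f(R_b)=N_{[0,R_b)}/N$; we set $f=0$ for an empty shell. Put $\bar N=\Delta E/2$, and choose $E_c$ uniformly in $[E,2E]$.

**Theorem 2.** (a) For fixed $\Delta E$ and $E\to\infty$,
$$
\langle N_A\rangle\to g(A)\bar N,\qquad \operatorname{Cov}(N_A,N_{A'})\to2g(A\cap A')\bar N .
$$
In particular,
$$
\big\langle(N_A-g(A)N)^2\big\rangle\to2g(A)\big(1-g(A)\big)\bar N. \tag{2}
$$
(b) Let $\Delta E\le E$ depend on $E$ in any way. Then $\sup_{R_b}|f(R_b)-g([0,R_b))|\to0$ in probability if and only if $\bar N\to\infty$.

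*Proof.* (a) The levels with $m=0$ have gaps tending to infinity and are negligible. The others occur twice. Two levels at distance $d$ lie in the same shell for a set of centers of length $(\Delta E-|d|)_+$. By (1), distinct pairs contribute $g(A)g(A')\bar N^2$ to $\langle N_AN_{A'}\rangle$ in the limit. Identical pairs contribute $g(A\cap A')\Delta E$. The mean follows from the level density.

(b) Fix $D\ge1$. Cut the shell into shells of width $D$ and a remainder contained in one more such shell. For large $E$, part (a) bounds the mean-square deviation of each count by $O(D)$. The triangle inequality in $L^2$ gives
$$
\|N_A/\bar N-g(A)\|_2=O(D^{-1/2}+D/\Delta E).
$$
If $\Delta E\to\infty$, let $E\to\infty$ and then $D\to\infty$. This gives convergence for each $R_b$. It is uniform because $f$ is monotone and the limit is continuous.

Conversely, suppose $\bar N$ is bounded along a subsequence. Then $N$ is bounded with probability at least $1/2$. A step function with boundedly many jumps stays a fixed distance from the continuous limit. ∎

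Since $E_{nm}\propto\hbar^2$, the same statements hold for $\hbar\to0$ in a fixed energy range. The exact condition is then $\Delta E/\hbar^2\to\infty$.

### B. General Discussion

Consider states labeled by actions $x\in\mathbb Z^2+\mu$, with a rational Maslov shift $\mu$. Let the energy curve $\gamma:I\to\mathbb R^2$ be analytic on an open interval $I$, with nonzero curvature and $w=\det(\gamma,\gamma')>0$. Assume that $x=r\gamma(\varphi)$, $r>0$, parametrizes an open convex cone $\mathcal C$ bijectively. Write $F(x)=r$ and $\varphi_x=\varphi$. Thus $\varphi_x$ labels the invariant torus, and $dx=\frac12w\,d(F^2)\,d\varphi$.

We can choose the parameter so that
$$
\gamma''=\sigma\gamma+2c(\varphi)\gamma',\qquad \sigma=\pm1. \tag{3}
$$
We assume that **$F^2$ is not a quadratic form**. Then $c\not\equiv0$, since otherwise (3) describes a centered conic.

A *symmetry plane* is a rational two-dimensional subspace of $\mathbb R^4$ that meets $\mathcal C^2$ and satisfies $F(x)=F(y)$ throughout the intersection. An example is $x=y$. A pair $v=(x,y)$ of states is *generic* if it lies on no symmetry plane.

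**Theorem 3.** Let $h$ be continuous with compact support in $(0,\infty)\times I^2\times\mathbb R$, and put
$$
h_Q(v)=h\big(F(x)^2/Q^2,\ \varphi_x,\ \varphi_y,\ F(x)^2-F(y)^2\big).
$$
The sum of $|h_Q(v)|$ over all pairs is $O(Q^2)$, and
$$
\lim_{Q\to\infty}\frac1{Q^2}\sum_{v\ \rm generic}h_Q(v)=\frac14\int h(t,\varphi,\psi,e)\,w(\varphi)w(\psi)\,dt\,d\varphi\,d\psi\,de. \tag{4}
$$

By approximation, (4) extends to compactly supported Riemann integrable $h$.

Suppose the true levels, in a suitable energy variable, satisfy
$$
\lambda_x=F(x)^2+b(\varphi_x)+o(1) \tag{5}
$$
uniformly on compact subsets of $I$, with $b$ continuous. Then (4) also holds with $\lambda$ in place of $F^2$. Indeed, shifting $e$ by $b(\varphi)-b(\psi)$ preserves the integral. Uniform continuity and the $O(Q^2)$ bound absorb the error.

**Corollary.** Assume (5), and let $A\subset I$ be a compact interval. Let $N_A$ count the states with $\varphi_x\in A$ and $|\lambda_x-T|\le\Delta/2$, where $T$ is uniform in $[Q^2,2Q^2]$. If $\Delta\le Q^2$ tends to infinity at any rate, then $N_A/\Delta\to\frac12\int_Aw$ in mean square.

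*Proof.* First fix $\Delta$. Generic pairs contribute the square of the mean to $\langle N_A^2\rangle$ in the limit. The other pairs have $F(x)=F(y)$, so they number $O(Q^2)$ independently of $\Delta$. Each contributes at most $\Delta/Q^2$. The variance therefore has upper limit $O(\Delta)$. Now subdivide as in Theorem 2(b). ∎

Ratios of these counts converge in probability to ratios of Liouville volumes. Any family of states with small density can be discarded by Markov's inequality. This applies to states near the ends of $I$ in the first two examples below.

## III. Examples

### A. Circular Sector

For a sector of opening angle $\pi/a$, the Bessel orders are $am$ with $m\ge1$. The energy curve is a linear image of the disk's curve, so $c$ is unchanged. The Bessel estimates of Appendix D hold for real orders and give (5). The Corollary therefore yields self-similarity for every opening angle.

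### B. Anharmonic Oscillators

Let $H=p_1^2+p_2^2+q_1^{2l}+aq_2^{2l}$, with integer $l\ge2$ and $a>0$. The one-dimensional levels are [21]
$$
C(n+\tfrac12)^p\big[1+C'(n+\tfrac12)^{-2}+o(n^{-2})\big],\qquad p=\frac{2l}{l+1}.
$$
Hence $\lambda=E^{2/p}$ satisfies (5) with $F(x)=(C_1x_1^p+C_2x_2^p)^{1/p}$. Classify states by the share $y$ of energy in the first mode. For every $a$, and in almost all shells of diverging mean population, the distribution of $y$ approaches the density proportional to $[y(1-y)]^{1/p-1}$.

### C. Square Billiard

Conics cannot all be included. The levels of the square are proportional to $n_1^2+n_2^2$. By Landau's theorem, only $O(E/\sqrt{\log E})$ distinct values lie below $E$. Almost all shells of width $o(\sqrt{\log E})$ are therefore empty.

Nor does a large actual population suffice. Cilleruelo [22] constructed circles with arbitrarily many lattice points, all arbitrarily close in angle to the axes. A shell containing just one such level has many eigenstates, but none with direction in $[\pi/8,3\pi/8]$. The classical fraction is $1/2$. So the proposal of [11] cannot hold for every populous shell of every system.

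## IV. Conclusion and Discussion

For the circular billiard, self-similarity holds in almost all shells exactly when their mean population diverges. Equation (2) is the variance of independent sampling, doubled by the degeneracy $m\leftrightarrow-m$. Reference [11] interprets self-similarity as a repulsion between similar eigenstates. In this system, Theorem 1 shows that there is no two-point repulsion at the scale of the level spacing.

Our proof gives no rate of convergence in $E$ and does not determine higher correlations. It also does not cover the mixed systems or the spin chain studied numerically in [11].

## Appendix A: From Pairs of Levels to Lattices

We write $X\lesssim Y$ for $X\le CY$, and $X\asymp Y$ if also $Y\lesssim X$. Let $G=\mathrm{SL}_4(\mathbb R)$.

### 1. The moving frame

For $s=(\varphi,\psi)\in I^2$ and $v=(x,y)\in\mathbb R^4$, define coordinates by
$$
x=x_0\gamma(\varphi)-x_1\gamma'(\varphi),\qquad y=y_0\gamma(\psi)-y_1\gamma'(\psi).
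$$
With $\delta=(w(\varphi)w(\psi)/4)^{1/4}$, set
$$
u(s)v=\delta\cdot\big(x_0+y_0,\ x_1-y_1,\ x_1+y_1,\ \sigma(x_0-y_0)\big).
$$
Then $\det u=\pm1$. Reversing one coordinate of $v$ if necessary, we take $u\in G$. Put
$$
a_R=\operatorname{diag}(R^{-1},1,1,R),\qquad u_R=a_Ru.
$$

Equation (3) gives $x_0'=\sigma x_1$, $x_1'=x_0-2cx_1$ and $w'=2cw$. Use coordinates $s_\pm$ with $\partial_\pm=\partial_\varphi\pm\partial_\psi$, and let $c_\pm=c(\varphi)\pm c(\psi)$. Direct substitution gives
$$
\partial_\pm u_R=\big(R\,\mathsf N_\pm+\mathsf M_\pm+\sigma R^{-1}\mathsf N_\pm^T\big)u_R. \tag{A1}
$$
Here, in terms of matrix units,
$$
\mathsf N_+=\mathsf E_{31}+\mathsf E_{42},\qquad \mathsf N_-=\mathsf E_{21}+\mathsf E_{43},
$$
$$
\mathsf M_\pm=\tfrac12c_\pm\operatorname{diag}(1,-1,-1,1)-c_\mp(\mathsf E_{23}+\mathsf E_{32}).
$$

The triples $\mathsf N_\pm,\mathsf N_\pm^T,\mathsf H_\pm=[\mathsf N_\pm,\mathsf N_\pm^T]$ span two commuting copies of $\mathfrak{sl}_2$, acting on $\mathbb R^4=\mathbb R^2\otimes\mathbb R^2$. Call their sum $\mathfrak h$. Its complement $\mathfrak{sl}_2\otimes\mathfrak{sl}_2$ in $\mathfrak{sl}_4$ is irreducible under $\mathfrak h$ and contains $\mathsf E_{32}$. By *weight* we mean an eigenvalue of $(\mathsf H_++\mathsf H_-)/2=\operatorname{diag}(-1,0,0,1)$. Thus $a_R$ acts by $R^j$ on weight $j$.

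**Lemma 1.** Let $V$ be a finite-dimensional representation of $G$ without nonzero fixed vectors, and let $U\subset I^2$ be a disc. The positive-weight part of $u(s)p$ has supremum $\gtrsim|p|$ on $U$, uniformly in $p\in V$. In particular, $\sup_U|u_R(s)p|\gtrsim R|p|$ for $R\ge1$.

*Proof.* By compactness of the unit sphere, it suffices to exclude $p\ne0$ for which $W=u(s)p$ has no positive-weight part on $U$. Let $W_j$, with $j\le0$, be its highest component that does not vanish identically.

The weight $j+1$ part of (A1), with $R=1$, gives $\mathsf N_\pm W_j=0$. Highest-weight vectors have nonnegative $\mathsf H_\pm$ eigenvalues. Hence $j=0$, and $W_0(s)$ is annihilated by $\mathfrak h$.

The weight-zero equation is now
$$
\partial_-W_0=\mathsf N_-W_{-1}+\mathsf M_-W_0.
$$
Projecting onto the eigenspace $\mathsf H_-=-2$ gives $c_+\mathsf E_{32}W_0\in\operatorname{im}\mathsf N_-$. This vector also lies in $\ker\mathsf N_-^T$, because $[\mathsf N_-^T,\mathsf E_{32}]=0$. These two subspaces intersect trivially in every finite-dimensional $\mathfrak{sl}_2$ module.

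The analytic function $c_+$ is nonzero on a dense set, so $\mathsf E_{32}W_0=0$. Since $\mathfrak h$ and $\mathsf E_{32}$ generate $\mathfrak{sl}_4$, the vector $W_0$ is fixed by $G$. Thus $W_0=0$, a contradiction. ∎

### 2. Cells and boxes

A *cell* $S$ is a square of side $1/R_*$ in the coordinates $s_\pm$. We use two kinds.

- A *bulk cell* is a sufficiently small square about any point of $I^2$. For it we set $\eta=1$, and constants may depend on $S$.
- A *glancing cell* occurs only for the disk, where $c=\cot\varphi$ (Appendix D). Its center lies in $[\eta,2\eta]^2$ with $\eta$ small, and $R_*=C_*/\eta$ for a large fixed $C_*$. Constants are independent of $\eta$.

The *scales* are $R=2^jR_*$, $j\ge0$. A *box* of scale $R$ is a dyadic subsquare of side $1/R$. In both cases $|c|\lesssim\eta^{-1}$ and $|c'|\lesssim\eta^{-2}$. For $s,s_0$ in one box and $t=R(s-s_0)$, Eq. (A1) gives
$$
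u_R(s)=\big[e^{t_+\mathsf N_++t_-\mathsf N_-}+O(\zeta)\big]u_R(s_0),\qquad \zeta=\frac1{R\eta}. \tag{A2}
$$
The error is measured in the $C^2$ norm in $t$. The choice of cell makes it as small as we need.

Let $\ell_1\le\dots\le\ell_4$ be the successive minima of $u_R(s)\mathbb Z^4$. Define the heights
$$
\alpha_i(R,s)=(\ell_1\cdots\ell_i)^{-1},\qquad\alpha_0=1,\qquad\beta=1+\alpha_1+\alpha_3.
$$
Standard geometry of numbers gives $\alpha_4\asymp1$ and
$$
\#\{v\in\mathbb Z^4:|u_R(s)v|\le\rho\}\lesssim\sum_{i=0}^4\rho^i\alpha_i. \tag{A3}
$$
Choose an integer $q\ge1$ with $q\mu\in\mathbb Z^2$. Pairs of states lie in $q^{-1}\mathbb Z^4$, so (A3) also bounds their number.

At the initial scale,
$$
\alpha_i(R_*,s)\lesssim\eta^{-2}. \tag{A4}
$$
This is immediate for bulk cells and is checked for glancing cells in Appendix D.

## Appendix B: Height Estimates

### 1. Averages over one box

Under $\mathfrak h$, the space $\wedge^2\mathbb R^4$ splits into two three-dimensional parts $V_\pm$. Each copy of $\mathfrak{sl}_2$ acts irreducibly on its own part and trivially on the other.

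**Lemma 2.** Let $R\le Q$ be scales, $L=Q/R$, and $0\ne\omega\in\wedge^i\mathbb R^4$. Put $X=|u_Q\omega|/|u_R\omega|$. Averages over any box of scale $R$ satisfy the following.

(a) For $i=1,3$, we have $\langle X^{-3/2}\rangle\lesssim L^{-1/6}$.

(b) For $i=2$, we have $\langle X^{-3/4}\rangle\lesssim L^{-1/4}$ and $\langle X^{-1}\rangle\lesssim1$.

(c) Let $i=2$ and $\varepsilon\ge C\zeta$, with $C$ large. Suppose both $V_\pm$ components of $u_R\omega$ have norm at least $\varepsilon|u_R\omega|$ throughout the box. Then $\langle X^{-1}\rangle\lesssim\varepsilon^{-2}L^{-1/3}$.

*Proof.* Normalize $Z=u_R\omega$ so that $|Z|\asymp1$ on the box. Then $X\asymp|a_LZ|$. All weights lie in $\{-1,0,1\}$, so $X\ge1/L$. Let $P(\tau)$ be the fraction of the box where $X\le\tau$.

For $i=1$, write $Z(0)=(z_1,z_2,z_3,z_4)$. Up to the error in (A2),
$$
Z_3=z_3+z_1t_+,\qquad Z_2=z_2+z_1t_-,\qquad Z_4=z_4+z_2t_++z_3t_-+z_1t_+t_- .
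$$
The case $i=3$ is the same, since $\wedge^3\mathbb R^4\cong\mathbb R^4$ under $\mathfrak h$. For $i=2$, suitable coordinates of weights $-1,0,1$ on $V_\pm$ are, up to the same error,
$$
z_1^\pm,\qquad z_2^\pm+z_1^\pm t_\pm,\qquad z_3^\pm+z_2^\pm t_\pm+\tfrac12z_1^\pm t_\pm^2 .
$$

In every case, some weight-one coordinate is $C^2$-close to a polynomial of degree at most two with coefficient norm $\asymp1$. One of its directional derivatives of order at most two is therefore bounded below throughout the box. The elementary sublevel estimate along lines gives
$$
P(\tau)\lesssim(\tau/L)^{1/2}. \tag{B1}
$$

Now take $s_0$ in the set $\{X\le\tau\}$, if it is nonempty. For $i=1,3$ and small $\tau$, we have $|z_1|\asymp1$. The map $t\mapsto(Z_3,Z_2)$ has derivative $z_1\mathrm{Id}+O(\zeta)$. The set thus has diameter $O(\tau)$ in $t$, and $P(\tau)\lesssim\tau^2$.

In case (c), for small $\tau/\varepsilon$, we likewise have $|z_1^\pm|\gtrsim\varepsilon$. The two weight-zero coordinates have derivative $\operatorname{diag}(z_1^+,z_1^-)+O(\zeta)$, so $P(\tau)\lesssim\tau^2/\varepsilon^2$. Both bounds are trivial for larger $\tau$.

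Finally,
$$
\langle X^{-p}\rangle=p\int_{1/L}^\infty\tau^{-p-1}P(\tau)\,d\tau.
$$
Inserting (B1) proves (b). For (a) and (c), use the quadratic bounds below $\tau=L^{-1/3}$ and (B1) above it. ∎

### 2. Avoidance

The bound $\langle X^{-1}\rangle\lesssim1$ alone would lose a logarithm when summed over scales. We remove this loss by showing that the hypothesis of (c) rarely fails.

A function $\phi$ is *$(C,\theta)$-good* on a domain if, for every disc $U$ in it and every $\varepsilon>0$,
$$
|\{s\in U:|\phi(s)|<\varepsilon\sup\nolimits_U|\phi|\}|\le C\varepsilon^\theta|U|.
$$
We use two results of Kleinbock and Margulis [18, Proposition 3.4 and Theorem 5.2].

- Near each point, all members of a finite-dimensional space of analytic functions are good with common constants. So are norms of vectors with such coordinates.
- Let $\xi:3^6U\to\mathrm{GL}_6(\mathbb R)$ be continuous and $0<\rho\le1/6$. Suppose that, for each nonzero decomposable $p\in\wedge^k\mathbb Z^6$ with $1\le k\le6$, the function $|\xi(s)p|$ is $(C,\theta)$-good on $3^6U$ and has supremum at least $\rho$ on $U$. Then $\xi(s)\mathbb Z^6$ has a nonzero vector shorter than $\varepsilon$ on a fraction $O((\varepsilon/\rho)^\theta)$ of $U$.

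**Lemma 3.** There are $C_0\ge1$ and $\theta>0$ with the following property. Fix $C$, and let $0<\varepsilon\le1$ satisfy $\varepsilon^{3/2}R\eta^{C_0}\ge1$. Consider the $s\in S$ for which some nonzero $\omega\in\wedge^2\mathbb Z^4$ has $|u_R\omega|\le C$, with one $V_\pm$ component of norm at most $C\varepsilon$. They form a fraction $O(\varepsilon^{\theta/2})$ of $S$.

*Proof.* The group $G$ acts on $\wedge^2\mathbb R^4=\mathbb R^6$ as the identity component of $\mathrm{SO}(3,3)$. It has no nonzero fixed vector in $\wedge^k\mathbb R^6$ for $1\le k\le5$. We claim that linear combinations of the matrix entries of $u$ in each such representation are uniformly good on a fixed large multiple of $S$, and that
$$
\sup_S|u_Rp|\gtrsim R\eta^{C_0}|p|. \tag{B2}
$$
For bulk cells this follows from analyticity and Lemma 1.

For glancing cells, Eq. (D4) shows that the entries are $(\sin\varphi\sin\psi)^{-3k}$ times entire functions. The prefactor is at least 1 and varies by a bounded factor on the enlarged cell. The entire functions are uniformly good on a fixed disc about the origin, which proves the first claim.

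Apply Lemma 1 on a fixed subdisc with closure in $I^2$. The entire part of some positive-weight coordinate of $up$ has supremum $\gtrsim|p|$ there. Since $|S|\asymp\eta^2$, goodness forces its supremum on $S$ to be $\gtrsim\eta^{2/\theta}|p|$. This proves (B2).

Let $d_\varepsilon$ multiply the small component by $\varepsilon^{-1/2}$ and the other by $\varepsilon^{1/2}$; there are two choices. It has determinant 1 and shrinks no exterior vector by more than the factor $\varepsilon^{3/2}$. By (B2), $\xi=d_\varepsilon u_R$ satisfies the Kleinbock–Margulis hypotheses on the disc circumscribing $S$, with $\rho\asymp1$. Each $\omega$ in the statement gives a vector of length $O(\varepsilon^{1/2})$ in $\xi(s)\mathbb Z^6$. ∎

### 3. Entrance scales

Moving $s$ within a box, or halving $R$, changes all lengths by at most a fixed factor $C_1$. Say that there is a *gap* at rank $i$ if $\ell_{i+1}>C_1^2\ell_i$.

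At a gap, the first $i$ minima span a rational subspace, and either move leaves this subspace unchanged. Let $\omega\in\wedge^i\mathbb Z^4$ be its primitive generator. Minkowski's second theorem gives $|u_R\omega|\asymp1/\alpha_i$. Each box carries at most one such $\omega$ of each rank, up to sign.

Fix a scale $Q$. The *entrance scale* of $s$ at rank $i$ is the least $R$ such that the gap is present at all scales from $R$ to $Q$. If there is no gap at $Q$, set $R=Q$ and $X=1$.

We have $\alpha_i^2=\alpha_{i-1}\alpha_{i+1}\ell_{i+1}/\ell_i$. At the entrance scale, either $\ell_{i+1}/\ell_i\le C_1^4$ or (A4) applies. Therefore
$$
\alpha_i(Q,s)\lesssim\frac{B_i(R,s)}{X(s)},\qquad B_i=\eta^{-2}+\sqrt{\alpha_{i-1}\alpha_{i+1}}. \tag{B3}
$$
Here $X$ is formed from the single $\omega$ of the box of scale $R$ containing $s$. The function $B_i$ varies by a bounded factor on that box.

**Proposition 4.** Let $S_R\subset S$ be the set with entrance scale $R$ at rank 2. There is $\kappa>0$ such that averages over $S$ satisfy
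$$
\langle\beta(Q)^{3/2}\rangle\lesssim\eta^{-3}, \tag{B4}
$$
$$
\langle\alpha_2(Q)\mathbf 1_{S_R}\rangle\lesssim\eta^{-2}\min(1,Y^{-\kappa}),\qquad Y=\min(Q/R,\ R\eta^{C_0}). \tag{B5}
$$
Consequently, $\langle\alpha_2(Q)\rangle\lesssim\eta^{-2}\log(2/\eta)$.

*Proof.* Let $U_1$ and $U_2$ be the maxima of $\langle\beta^{3/2}\rangle$ and $\langle\alpha_2^{3/4}\rangle$ over scales up to $Q$. We have
$$
B_1,B_3\lesssim\eta^{-2}+\alpha_2^{1/2},\qquad B_2\lesssim\eta^{-2}+\beta.
$$
Raise (B3) to the appropriate power, integrate box by box using Lemma 2(a,b), and sum the geometric series over entrance scales. This gives
$$
U_1\lesssim\eta^{-3}+U_2,\qquad U_2\lesssim\eta^{-3/2}+U_1^{1/2}.
$$
Hence (B4) holds, and $\|B_2\|_{3/2}\lesssim\eta^{-2}$.

Lemma 2(b) now bounds the left side of (B5) by $O(\eta^{-2})$, which suffices for bounded $Y$. For large $Y$, take $\varepsilon=Y^{-1/12}$. Then $\zeta\le1/Y$ is much smaller than $\varepsilon$, and the hypothesis of Lemma 3 holds.

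Boxes satisfying Lemma 2(c) contribute $O(\eta^{-2}Y^{-1/6})$. In any other box carrying a gap, $|u_R\omega|\asymp\ell_1\ell_2\lesssim1$, and one component is $O(\varepsilon)$ at some point. By (A2), that component is $O(\varepsilon)$ throughout the box. Lemma 3 bounds the total fraction of these boxes by $O(\varepsilon^{\theta/2})$. By Lemma 2(b) and Hölder's inequality, they contribute $O(\eta^{-2}\varepsilon^{\theta/6})$.

This proves (B5). Summing over $R$ gives the last claim. ∎

## Appendix C: Equidistribution and Proof of Theorem 3

Let $S$ be a bulk cell. Let $\Gamma\subset\mathrm{SL}_4(\mathbb Z)$ be the principal congruence subgroup of level $q$, which preserves $(\mathbb Z^2+\mu)^2$. Put $\alpha=\max_i\alpha_i$. Proposition 4 gives
$$
\langle\alpha(Q)\rangle\lesssim1. \tag{C1}
$$
Rounding $Q$ to a scale changes lengths by a bounded factor, so we may use these estimates for all large $Q$.

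### 1. Equidistribution

We use Ratner's theorem with the Dani–Margulis linearization, in the form given by Mozes and Shah [23, Theorem 2.2 and Sec. 3]. Let $\nu$ be a probability measure on $G/\Gamma$, invariant under a nontrivial unipotent one-parameter group and different from Haar measure. Then there are a compact set $K$ with $\nu(K)>0$, a vector $p_0\in V=\wedge^d\mathfrak{sl}_4$ not fixed by $G$, a subspace $V_0\subset V$ and $T>0$ with these properties.

1. The orbit $\Gamma p_0$ is closed and discrete.
2. For $\xi\Gamma\in K$, the set $\xi\Gamma p_0$ contains a point of $V_0$ of norm less than $T$.
3. For every $T'$ there are $\rho>0$ and a neighborhood of $K$ on which $\xi\Gamma p_0$ has at most one point, up to sign, with $|p|<T'$ and $\operatorname{dist}(p,V_0)<\rho$.

**Proposition 5.** For $s$ uniform in any disc $U\subset S$, the law of $u_Q(s)\Gamma$ tends to Haar measure.

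*Proof.* By (C1) and Mahler's criterion, every subsequential limit $\nu$ is a probability measure. By (A1), shifting $s_+$ by $t/Q$ multiplies $u_Q$ on the left by $e^{t\mathsf N_+}+o(1)$. Thus $\nu$ is invariant under this unipotent group.

Suppose $\nu$ is not Haar measure. Decompose $V$ into its fixed subspace and an invariant complement. The fixed component is constant on $\Gamma p_0$. By property 1, the other component is bounded away from zero. Lemma 1 then gives
$$
\inf_{p\in\Gamma p_0}\sup_U|u_Qp|\to\infty. \tag{C2}
$$

Fix $0<\varepsilon<1$, and apply property 3 with $T'=T/\varepsilon$. Put
$$
\Omega_1=\{|p|<T,\ \operatorname{dist}(p,V_0)<\varepsilon\rho\},\qquad
\Omega_2=\{|p|<T/\varepsilon,\ \operatorname{dist}(p,V_0)<\rho\}.
$$
Choose an open neighborhood $\mathcal O$ of $K$ on which property 3 holds and $\xi\Gamma p_0$ meets $\Omega_1$. Let $U'=\{s\in U:u_Q(s)\Gamma\in\mathcal O\}$.

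For $s\in U'$, choose $p_s\in\Gamma p_0$ with $u_Q(s)p_s\in\Omega_1$. Let $U_s$ be the largest disc centered at $s$ on which $u_Qp_s\in\Omega_2$. By (C2), $U_s\subset3U$ for large $Q$. By uniqueness, $u_Qp_s\in\Omega_1$ at every point of $U'\cap U_s$.

One of the two functions defining $\Omega_2$ reaches its bound on $\partial U_s$. Both are uniformly good on $3U$, because the cell is small. Hence $|U'\cap U_s|\lesssim\varepsilon^\theta|U_s|$. Besicovitch's covering theorem gives $|U'|\lesssim\varepsilon^\theta|U|$. Thus $\nu(K)\lesssim\varepsilon^\theta$ for every $\varepsilon$, a contradiction. ∎

We also need Siegel's formula for continuous $\Phi$ with compact support in $\mathbb R^4\setminus\{0\}$:
$$
\int_{G/\Gamma}\sum_{v\in(\mathbb Z^2+\mu)^2}\Phi(\xi v)\,d\xi=\int\Phi. \tag{C3}
$$
Indeed, $\alpha$ is integrable by (C1) and Proposition 5. The left side therefore defines an invariant Radon measure, which is a multiple of Lebesgue measure. Large balls and dominated convergence show that the multiple is 1.

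### 2. Counting pairs

By a partition of unity, assume that $h\ge0$ and that its support in $s$ lies in the interior of $S$. Choose a continuous, compactly supported $\chi\ge0$ on $\mathbb R^2$ with integral 1. For $z_1>0$, define
$$
\Phi_s(\delta z)=h\Big(\frac{z_1^2}4,\ s,\ \sigma(z_1z_4-z_2z_3)\Big)\,
\chi\Big(\frac{z_3+z_2}{z_1},\frac{z_3-z_2}{z_1}\Big),
$$
and set $\Phi_s=0$ elsewhere. These functions have a common compact support avoiding the origin.

Write $s_v=(\varphi_x,\varphi_y)$. When $F(x)\asymp Q$ and $\varphi-\varphi_x=O(1/Q)$, Taylor's formula and (3) give
$$
F(x)^2=x_0^2-\sigma x_1^2+O(1/Q),\qquad x_1/x_0=\varphi-\varphi_x+O(Q^{-2}).
$$
Consequently,
$$
\Phi_s(u_Q(s)v)=h_Q(v)\,\chi(Q(s-s_v))+o(1)
$$
uniformly. Both displayed terms vanish unless $s_v\in S$, $|s-s_v|\lesssim1/Q$, $F(x)\asymp Q$ and $F(x)^2-F(y)^2=O(1)$.

Each such pair satisfies $|u_Q(s)v|\lesssim1$ on a box of area $\asymp Q^{-2}$. By (A3) and (C1), there are $O(Q^2)$ of them. This proves the first assertion of Theorem 3 and gives
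$$
\frac1{Q^2}\sum_{v\ \rm generic}h_Q(v)=\int_S\sum_{v\ \rm generic}\Phi_s(u_Q(s)v)\,ds+o(1), \tag{C4}
$$
where $ds=d\varphi\,d\psi$. Integrating over $v$ instead of summing, and using $\det u_Q=1$, shows that $\int_S\int\Phi_s$ equals the right side of (4).

Insert in (C4) a continuous cutoff equal to 1 for $\alpha\le M$ and 0 for $\alpha\ge2M$. First include all pairs. By Proposition 5 and (C3), the integral tends to $\int_S\int\Phi_s$ as $Q\to\infty$ and then $M\to\infty$.

Nongeneric pairs have $z_1z_4-z_2z_3=O(1/Q)$. Their contribution under the cutoff is bounded by that of a test function with arbitrarily small integral, so it tends to zero.

It remains to bound the generic contribution from $\{\alpha>M\}$. This set has measure $O(1/M)$, so (B4) gives $\int_{\alpha>M}\beta\lesssim M^{-1/3}$. By (A3), the integrand is $O(\beta+\alpha_2)$. Fix a large $R_1$, and split according to the rank-2 entrance scale $R$.

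- **$R\ge Q/R_1$.** Here (B3) and $X\ge1/R_1$ give $\alpha_2(Q)\lesssim R_1\beta(R)\lesssim R_1^2\beta(Q)$.

- **$R_1<R<Q/R_1$.** By (B5), the integral of $\alpha_2$ over this set is $O(R_1^{-\kappa})$.

- **$R\le R_1$.** Since $|u_R\omega|\lesssim1$, the plane $\omega$ belongs to a finite set independent of $Q$. If a contributing vector lies outside $\omega$, then $\ell_3\lesssim1$ at scale $Q$, and $\alpha_2=\ell_3\alpha_3\lesssim\beta$. Otherwise all contributing vectors lie in $\omega$.

In the last situation, a symmetry plane contains no generic pairs. On any other plane meeting $\mathcal C^2$, the function $F(x)-F(y)$ is analytic and not identically zero on a convex domain. Its zero set has area zero. The relevant points $v/Q$ lie in a fixed compact set and in a shrinking neighborhood of this zero set. They therefore number $o(Q^2)$, and each contributes $O(Q^{-2})$ to (C4).

The total contribution from $\{\alpha>M\}$ is thus
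$$
O(R_1^2M^{-1/3}+R_1^{-\kappa})+o(1).
$$
Letting $Q$, $M$ and $R_1$ tend to infinity in this order proves Theorem 3. ∎

## Appendix D: Whispering-Gallery States and Proof of Theorem 1

### 1. The energy curve

For the disk, take $x=(m,n-\frac14)$ and
$$
\gamma(\varphi)=\Big(\cos\varphi,\ \frac{\sin\varphi-\varphi\cos\varphi}\pi\Big),\qquad0<\varphi<\pi.
$$
Then $\sigma=1$, $c=\cot\varphi$ and $w=\sin^2\varphi/\pi$. The states with $m\ge0$ are the lattice points with $\varphi\le\pi/2$.

Let $\theta_m$ be the Bessel phase, so that $\theta_m(k_{nm})=\pi(n-\frac12)$. Put
$$
\tilde\theta_m(k)=\sqrt{k^2-m^2}-m\arccos(m/k)-\pi/4.
$$
Filonov, Levitin, Polterovich and Sher [19] prove that, for $k>m\ge0$,
$$
0<\tilde\theta_m(k)-\theta_m(k)<\frac{3k^2+2m^2}{24(k^2-m^2)^{3/2}}.
$$
We have $\tilde\theta_m(F)=\pi(n-\frac12)$, and $\tilde\theta_m'\ge\sin\varphi$ beyond $F$. Hence $0<k_{nm}-F<5/(24F\sin^4\varphi)$. Also $\frac34\pi\le F(\sin\varphi-\varphi\cos\varphi)\le F\varphi^3/3$. Together these give
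$$
F\varphi^3\gtrsim1,\qquad k_{nm}-F\lesssim F^{1/3},\qquad0<k_{nm}^2-F^2\lesssim\varphi^{-4}. \tag{D1}
$$
In particular, $\Re_{nm}=\cos\varphi+o(1)$. Counting lattice points gives the density $w\,d\varphi=dg/4$ per unit energy.

On compact subsets of $(0,\pi/2)$, Debye's expansion [20] gives (5) for $\lambda=k_{nm}^2$:
$$
k_{nm}^2=F^2+\frac{3+2\cos^2\varphi}{12\sin^4\varphi}+o(1). \tag{D2}
$$

### 2. Symmetry planes

Suppose one projection of a symmetry plane to $\mathbb R^2$ has rank one. Then $F(x)=F(y)$ is linear on its intersection with $\mathcal C^2$. Curvature forces the other projection to have rank one too. The plane is then a product of two lines, on which $F(x)=F(y)$ cannot hold identically.

Thus the plane is $y=\mathsf Tx$ with $\mathsf T$ invertible, and locally $\mathsf T\gamma(\varphi)=\gamma(\psi(\varphi))$. Differentiating twice and using (3) gives $\psi'=\pm1$ and $\cot\psi=\psi'\cot\varphi$. Hence $\psi=\varphi$ or $\psi=\pi-\varphi$. For $m,m'\ge0$, the only nongeneric pairs are therefore $x=y$.

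By (D2), Theorem 3 now gives the pair asymptotics in (1) when $F^2/E$ is restricted to a compact subinterval of $(0,\infty)$ and the angles to a compact subinterval of $(0,\pi/2)$.

### 3. Removing the restrictions

For a set $\mathcal X$ of states, let $n_j$ count those with $\lambda\in[j,j+1)$, and put $\|\mathcal X\|^2=\sum_jn_j^2$. This norm is subadditive under unions. By Cauchy–Schwarz, the number of pairs in $\mathcal X\times\mathcal Y$ at bounded energy distance is $O(\|\mathcal X\|\|\mathcal Y\|)$. We claim that, for small $\eta$ and all $Q$,
$$
\|\{Q\le F\le2Q,\ \eta\le\varphi\le2\eta\}\|^2\lesssim Q^2\eta. \tag{D3}
$$

Cover $[\eta,2\eta]^2$ by boundedly many glancing cells. For $x=(m,r)$, the frame is given by
$$
x_0=\frac{m\varphi+\pi r}{\sin\varphi},\qquad x_1=\partial_\varphi x_0,\qquad
\delta=\Big(\frac{\sin\varphi\sin\psi}{2\pi}\Big)^{1/2}\asymp\eta. \tag{D4}
$$
Under $u_{R_*}$, the independent vectors $(1,0,1,0)$, $(1,0,0,0)$, $(0,1,0,0)$, $(0,0,0,1)$ have lengths $O(\eta^2)$, $O(1)$, $O(\eta^{-1})$, $O(\eta^{-1})$. Since $\ell_1\ell_2\ell_3\ell_4\asymp1$, these are the orders of the successive minima. This proves (A4).

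If the set in (D3) is nonempty, then $Q\eta^3\gtrsim1$ by (D1). We can therefore choose a scale $Q'\asymp Q\eta^2$. A pair in the same unit interval of $\lambda$ has $|F(x)-F(y)|\lesssim\eta^{-4}/Q$, again by (D1).

For $s$ in the box of scale $Q'$ containing $s_v$, Taylor's formula gives
$$
x_1,\ y_1=O(Q/Q'),\qquad x_0-F(x),\ y_0-F(y)=O(Q/Q'^2).
$$
Hence $|u_{Q'}(s)v|\lesssim\delta\eta^{-2}\lesssim\eta^{-1}$. By (A3) and Proposition 4, the number of such pairs in one cell is at most a constant times
$$
Q'^2|S|\sum_{i=0}^4\eta^{-i}\langle\alpha_i(Q')\rangle\lesssim Q^2\eta^4\cdot\eta^2\cdot\eta^{-5}=Q^2\eta.
$$
This proves (D3).

Summing dyadically, the states with $F\le Q$ and $\varphi\le\eta$ have norm $O(Q\eta^{1/2})$. Away from $\varphi=0$, we have $\lambda=F^2+O(1)$ by (D1), so Theorem 3 bounds the remaining pairs. All states with $F\le Q$ therefore have norm $O(Q)$, and those with $F\le\eta Q$ have norm $O(\eta Q)$.

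Finally, $\pi/2$ is an interior point of $I$. Theorem 3 and the diagonal count show that the states with $F\le Q$ and $\pi/2-\eta\le\varphi\le\pi/2$ have squared norm at most $(C\eta+o(1))Q^2$.

Take $Q\asymp\sqrt E$. The pairs omitted by the restrictions number at most $(C\eta^{1/2}+o(1))E$. Letting $E\to\infty$ and then $\eta\to0$ proves Theorem 1. ∎
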